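\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sC}{\mathsf C}
\newcommand{\sK}{\mathsf K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\Var}{Var}

\title[Exit sets of the vector valued GFF and mean curvature flow]{Sharp threshold for the exit sets of the vector valued GFF and mean curvature flow}
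\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Explore an $\R^N$-valued Gaussian free field in a planar box of size $n$, starting from the boundary, through sites of norm at most $R$ and with jumps of length at most $k$. Aru, Garban and Sep\'ulveda proved that for $N\geq2$ the resulting \emph{exit set} is degenerate when $R+\log k=o((\log n)^{1/6})$. We find the threshold together with its constant: the exit set becomes macroscopic when $\sqrt{2\pi}R+2\log k$ crosses $\sqrt{(N-1)\log n}$. Below the threshold we obtain the exponent of its depth.

\smallskip
The reason for this value is geometric. Under a change of scale on the lattice, the set of allowed values of the field moves by mean curvature in $\R^N$, and the threshold is the extinction time of a sphere. We prove a corresponding statement for arbitrary closed sets of values.
\end{abstract}

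\maketitle

\section{Introduction}

\subsection*{Exit sets of the vector valued Gaussian free field.}
Let $N\geq 2$ and $\Lambda_n=[-n,n]^2\cap\Z^2$. Let $\phi:\Lambda_n\to\R^N$ be the Gaussian free field (GFF) which vanishes on $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$ and has density proportional to
\[
\exp\Big(-\frac12\sum_{x\sim y}\|\phi(x)-\phi(y)\|^2\Big).
\]
Given $R>0$ and an integer $k\geq1$, call a site \emph{low} if $\|\phi(x)\|\leq R$. A \emph{$k$-path} is a sequence of sites whose consecutive terms are at graph distance at most $k$. The \emph{exit set} $A_{R,k}$ consists of the sites of $\Lambda_n$ within graph distance $k$ of a $k$-path of low sites started on $\partial\Lambda_n$. Its \emph{depth} is the largest distance from one of its points to $\partial\Lambda_n$.

These sets were introduced by Aru, Garban and Sep\'ulveda \cite{AGS} in order to describe the random conductances which appear when the classical Heisenberg model is projected onto an $XY$ model. What is known depends on the number of components.
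\begin{itemize}
\item For the scalar field, low paths are easy to find. Gao, Nolin and Qian \cite{GNQ} constructed macroscopic low crossings with $R=C\sqrt{\log\log n}$, and Fang and Xu \cite{FX} proved that the level needed for a bulk crossing is tight.
\item For $N\geq2$, a Mermin--Wagner argument shows that $A_{R,k}$ avoids $\Lambda_{(1-\eps)n}$ with high probability if $(R+\log k)^6=o(\log n)$ \cite[Theorem 1.1]{AGS}. We know of no later improvement. Exponential decay for the Heisenberg model itself has recently been proved \cite{OAI,DHY}, and we do not use it.
\end{itemize}

\subsection*{Main results.}
Define the length
\begin{equation}\label{e.xi}
\xi=\xi(R,k):=\exp\left(\frac{(\sqrt{2\pi}\,R+2\log k)^2}{N-1}\right).
\end{equation}
Our first result says that the exit set penetrates to distance $\xi^{1+o(1)}$, up to a logarithmic factor in the volume.

\begin{theorem}\label{th.main}
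Let $N\geq2$ and $\delta\in(0,1)$. There exist $c,\xi_0>0$ such that the following holds for all $n\geq2$, $R\geq1$ and $k\geq1$ with $\xi(R,k)\geq\xi_0$.
\begin{enumerate}[i)]
\item For every $r\geq0$, $\ \P[\dep(A_{R,k})\geq r]\leq n^2\exp(-r/\xi^{1+\delta})$.
\item $\P\big[\dep(A_{R,k})\geq\min(\xi^{1-\delta},(1-\delta)n)\big]\geq1-\xi^{-c}$.
\end{enumerate}
\end{theorem}

Since $A_{R,k}$ increases with $R$, the sharp threshold follows at once.

\begin{corollary}\label{c.main}
Let $N\geq2$, and let $R=R(n)\geq1$ and $k=k(n)\geq1$ be such that
\[
\frac{(\sqrt{2\pi}\,R+2\log k)^2}{(N-1)\log n}\longrightarrow\gamma\in[0,\infty].
\]
Then $\log\dep(A_{R,k})/\log n\to\min(\gamma,1)$ in probability, and for every $\eps\in(0,1)$,
\[
\lim_{n\to\infty}\P\big[A_{R,k}\cap\Lambda_{(1-\eps)n}\neq\emptyset\big]=
\begin{cases}0&\text{if }\gamma<1,\\ 1&\text{if }\gamma>1.\end{cases}
\]
In particular, for bounded jumps the critical level is $(1+o(1))\sqrt{\frac{N-1}{2\pi}\log n}$.
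\end{corollary}

Our second result replaces the ball by an arbitrary closed set $S\subset\R^N$. By a \emph{smooth flow} we mean a smooth family $(M_t)_{t\in[t_0,t_1]}$ of compact connected embedded hypersurfaces whose velocity is one half of the mean curvature vector. For instance, the squared radius of a sphere decreases at rate $N-1$. The \emph{level set flow} $(F_t(S))_{t\geq0}$ is the largest closed subset of space-time with $F_0(S)=S$ such that any smooth flow which is disjoint from it at its initial time stays disjoint from it (see \cite[Section 10]{Ilm} and \cite{HW}).

\begin{theorem}\label{th.mcf}
Let $N\geq2$, let $S\subset\R^N$ be closed and let $v\notin F_1(S)$. There is $c>0$ such that for large $n$, with probability at least $1-n^{-c}$, there is a nearest-neighbour circuit around the origin in $\{n/4\leq|y|_\infty\leq n/2\}$ along which
\[
v+\sqrt{\frac{2\pi}{\log n}}\;\phi(y)\notin S .
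\]
\end{theorem}

The theorem can be applied both to a domain and to its complement. If the boundary of a bounded domain $\Omega_0$ follows a smooth flow $(\partial\Omega_t)_{t\leq1}$, we obtain a circuit with values inside $\Omega_0$ when $v\in\Omega_1$, and one with values outside $\overline{\Omega}_0$ when $v\notin\overline\Omega_1$.

\begin{remark}
We only identify the leading order: the case $\gamma=1$ and the width of the critical window remain open. By Le Jan's isomorphism our results also locate the threshold for low crossings of the random walk loop soup of intensity $N/2$. The proof does not cover the intensities in $(1/2,1)$, which are asked about in \cite{GNQ}.
\end{remark}

\subsection*{Idea of the proof.}
Reveal $\phi$ from coarse to fine scales. At each site one sees an $N$-dimensional Brownian motion, and its signed distance to a smooth flow run backwards is close to a martingale. We couple all these martingales simultaneously with a single \emph{scalar} field $W$. By symmetry, $W$ has macroscopic level lines at height close to zero, and along such a line the vector field stays close to the moving hypersurface at almost all scales. The delicate point is the precision of the coupling. Over a fraction $\eps$ of the scales, curvature displaces the hypersurface by order $\eps$. The obvious coupling has an error of the same order at exceptional sites, which a level line may well visit. We construct one whose error is $O(\eps^{13/12})$ at all the sites that matter.

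Several ingredients have precedents. Mean curvature flow is known in physics as the renormalisation flow of Dirichlet sigma models \cite{BaS}. Comparison with smooth flows is the method of Ilmanen \cite{Ilm} and of Barles and Souganidis \cite{BS}. Etheridge, Freeman and Penington \cite{EFP} apply It\^o's formula to the signed distance in their study of branching Brownian motion with majority voting. Coupling martingales through square roots of their covariances appears in \cite{EMZ}. The decoupling by loop soups in Section \ref{s.depth} is that of \cite[Section 4]{AGS}.

\section{Setup and preliminaries}

\subsection{Notations.}
Put $g=1/(2\pi)$. We write $|\cdot|$ for the sup norm on $\R^2$, $B(z,r)=\{y\in\Z^2:|y-z|\leq r\}$, and $\nabla^i$ for the collection of discrete derivatives of order $i$. For $z\in\Z^2$ and $s\geq0$ we use three nested annuli of $\R^2$:
\begin{gather*}
\A^-(z,s)=\{4e^s\leq|y-z|\leq5e^s\},\qquad \A(z,s)=\{3e^s\leq|y-z|\leq6e^s\},\\
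\A^+(z,s)=\{2e^s\leq|y-z|\leq7e^s\}.
\end{gather*}
A \emph{circuit} in one of them is a simple closed nearest-neighbour path in it which surrounds $z$. The $\R^N$-valued GFF vanishing outside a finite set $D$ is denoted by $\phi^D$. Constants $c,C>0$ may change from line to line and may depend on $N$.

\subsection{A non-degenerate finite range decomposition.}
We use Bauerschmidt's construction \cite{Bau}, with a profile chosen so that the Fourier transform is also bounded from below. Let $\mu(p)=4-2\cos p_1-2\cos p_2$ for $p\in[-\pi,\pi]^2$.

\begin{lemma}\label{l.frd}
There exist $c_*>0$ and translation invariant covariances $(\sC_s)_{s\geq0}$ on $\Z^2$ such that $\sC_s(x,y)=0$ for $|x-y|>e^s$ and
\begin{equation}\label{e.fourier}
c_*+\int_0^\infty\hat\sC_s(p)\,ds=\frac1{\mu(p)},\qquad \hat\sC_s(p)\asymp e^{2s}(1+e^s|p|)^{-10}.
\end{equation}
\end{lemma}

\begin{proof}
Take an even non-negative Schwartz function with Fourier transform supported in $[-1,1]$, and convolve it with $(1+x^2)^{-5}$. After normalisation we get an even $\varphi\asymp(1+|x|)^{-10}$ with $\hat\varphi$ supported in $[-1,1]$ and $\int_0^\infty r\varphi(r)\,dr=1$. Write $\mu=8\sin^2(\vartheta/2)$ with $\vartheta\in[0,\pi]$, so that $\vartheta\asymp|p|$, and set
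\[
w_r=\sum_{m\in\Z}\varphi(r(\vartheta-2\pi m)).
\]
By Poisson summation, $w_r$ is a polynomial of degree at most $r$ in $\cos\vartheta=1-\mu/4$. In particular it does not depend on $p$ for $r<1$. For $r\geq1$ we have $w_r\asymp(1+r\vartheta)^{-10}$. Finally $\int_0^\infty rw_r\,dr=\sum_m(\vartheta-2\pi m)^{-2}=2/\mu$. We take $\hat\sC_s=\frac12e^{2s}w_{e^s}$ and $c_*=\frac12\int_0^1rw_r\,dr$.
\end{proof}

Let $(\beta_r(y))_{y\in\Z^2}$ be independent Brownian motions in $\R^N$, and let $\phi_{\leq0}$ be an independent field of i.i.d.\ $\mathcal N(0,c_*I_N)$ vectors. For $0\leq a\leq b$ put
\[
\phi_{a,b}=\int_a^b\sC_r^{1/2}\,d\beta_r,\qquad\phi_{\leq b}=\phi_{\leq0}+\phi_{0,b},\qquad\sigma(s)=\Var\phi^1_{\leq s}(0),
\]
where superscripts denote coordinates. The following facts come from integrating \eqref{e.fourier}. First, $\sC_s(0,0)\asymp1$ and
\[
\sigma(s)=\frac1{(2\pi)^2}\int_{|p|>e^{-s}}\frac{dp}{\mu(p)}+O(1)=gs+O(1).
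\]
Second,
\begin{equation}\label{e.deriv}
\|\nabla^i\sC_s(x,\cdot)\|_{\ell^2}\leq Ce^{(1-i)s}\quad(i\leq5),\qquad\int|p|^{2i}\hat\sC_s(p)\,dp\leq Ce^{-2is}\quad(i\leq3).
\end{equation}
Thus $\nabla^i\phi_{s,b}(y)$ has variance $O(e^{-2is})$ for $1\leq i\leq3$. On a box of size $r$, $\max|F|^2$ is bounded by the average of $C\sum_{i\leq2}r^{2i}|\nabla^iF|^2$. Applying this to $F=\nabla\phi_{s,b}$ gives, uniformly in $b\leq\infty$,
\begin{equation}\label{e.sob}
\E\max_{B(z,10e^s)}\|\nabla\phi_{s,b}\|^2\leq Ce^{-2s}.
\end{equation}
The finite range property shows that for $y\neq y'$, the covariances of $\phi_{\leq s}$ and of $\phi_{a,s}$ at $y,y'$ are at most $C\log_+(e^s/|y-y'|)$ in absolute value.

For $0\leq a\leq b-2$, let $J=\{a,a+2,a+4,\dots\}\cap[a,b-2]$. If $j<j'$ are in $J$, then $\A^+(z,j)$ and $\A^+(z,j')$ are at distance more than $e^{j'}$. Computing covariances, we get:
\begin{equation}\label{e.indep}
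\parbox{0.84\textwidth}{the fields $\phi_{\leq j}|_{\A^+(z,j)}$, $j\in J$, are independent of each other and of the family $(\phi_{j,b}|_{\A^+(z,j)})_{j\in J}$.}
\end{equation}

The intervals $I_j=[j,j+4]\cap[a,b]$, $j\in J$, cover $[a,b]$. We measure the oscillation around $z$ at scale $j$ by
\[
Z_j(z)=\sup_{s\in I_j}\Big(\|\phi_{j,s}(z)\|+e^s\max_{B(z,10e^s)}\|\nabla\phi_{s,b}\|\Big).
\]

\begin{lemma}\label{l.osc}
For all $x\geq0$, $\ \P\big[\sum_{j\in J}Z_j(z)^2>C(b-a+x)\big]\leq e^{-x}$.
\end{lemma}

\begin{proof}
Doob's inequality and \eqref{e.sob} give $\E Z_j^2\leq C$. If $d\beta_r$ is shifted by $h_r\,dr$, then by \eqref{e.deriv} $Z_j$ changes by at most $C\int_j^be^{j-r}\|h_r\|_{\ell^2}\,dr$. By Cauchy--Schwarz, the sum over $j$ of the squares of these changes is at most $C\int\|h_r\|_{\ell^2}^2\,dr$. So $(\sum_jZ_j^2)^{1/2}$ is $C$-Lipschitz in the Cameron--Martin directions, and Gaussian concentration applies.
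\end{proof}

\subsection{Comparison with the GFF in a box.}

\begin{lemma}\label{l.comp}
Fix $L>10$. Let $D$ be a box which contains $B(z,10e^s)$ but not $B(z,Le^s)$. One can couple the fields so that $\phi^D=\phi_{\leq s}+f$ on $B(z,7e^s)$, where $f$ is independent of $\phi_{\leq s}|_{B(z,7e^s)}$ and
\[
\P\Big[\max_{B(z,7e^s)}\|f\|>x\Big]\leq Ce^{-cx^2},
\]
with constants depending only on $L$ and $N$.
\end{lemma}

\begin{proof}
Let $\psi=\lim_{b\to\infty}(\phi_{s,b}-\phi_{s,b}(z))$, and let $H$ be the harmonic extension into $D$ of the values outside $D$. By \eqref{e.fourier}, $(I-H)(\phi_{\leq s}+\psi)$ has the law of $\phi^D$. Put $f=\psi-h$ with $h=H(\phi_{\leq s}+\psi)$. By the finite range property, $f$ is independent of $\phi_{\leq s}$ restricted to $B(z,8e^s)$. On this box the Green function of $D$ is at most $gs+C$ on the diagonal, by comparison with a half-plane. Hence $f$ has bounded variance there.

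By \eqref{e.sob}, $\E\max_{B(z,8e^s)}\|\psi\|^2\leq C$, so $h$ has bounded variance on $B(z,8e^s)$ too. As $h$ is harmonic, its maximum on $B(z,7e^s)$ is at most $C$ times the average of $\|h\|$ on $B(z,8e^s)$. Thus $\E\max_{B(z,7e^s)}\|f\|\leq C$, and the Borell--TIS inequality concludes.
\end{proof}

\subsection{Circuits for the scalar field.}
The letter $W$ will always denote a scalar copy of one coordinate of $\phi$.

\begin{lemma}\label{l.scalar}
For all $s,K\geq0$, with probability at least $1-Ce^{-cK^2}$, the annulus $\A^-(z,s)$ contains a circuit on which $W_{\leq s}\geq-K$ and a circuit on which $W_{\leq s}\leq K$.
\end{lemma}

\begin{proof}
By symmetry and Lemma \ref{l.comp}, it is enough to find the first circuit for the scalar GFF $W^D$ in $D=B(z,10e^s)$. Wire $D^c$ into one vertex and run a continuous time random walk until its local time at that vertex is $K^2/2$. If $\mathcal L$ is its field of local times, then $\sqrt{2\mathcal L}$ is stochastically dominated by $(W^D+K)_+$ (\cite[Theorem 3.1]{Zhai}, a variant of \cite[Theorem 3]{Lupu}). So it suffices that the trace of the walk contains a circuit.

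Each boundary edge starts a Poisson number of excursions, with mean $K^2/2$. There are of order $e^s$ such edges in the middle half of a side. By gambler's ruin and the invariance principle, an excursion started from one of them draws a circuit in $\A^-(z,s)$ with probability at least $ce^{-s}$. The number of successful excursions is therefore Poisson with mean at least $cK^2$.
\end{proof}

\section{Circuits propagate along mean curvature flow}\label{s.flow}

In this section we prove a renormalisation statement which implies both of our theorems. A parameter $\lambda$ tends to infinity along a sequence. Fields are measured in units of $\sqrt\lambda$, and the scale $s$ corresponds to the \emph{time}
\[
\tau(s)=\sigma(s)/\lambda .
\]
For each $\lambda$ we are given a scale $s_0\geq0$, with $s_0=o(\lambda)$, and a translation invariant \emph{rule}. Given $\psi:\Z^2\to\R^N$, the rule declares each site $y$ \emph{good} or \emph{bad} according to $\psi|_{B(y,e^{s_0})}$. For $s\geq s_0$ and a deterministic \emph{background} $f:\Z^2\to\R^N$, let
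\[
p(s,f)=\P\big[\A(0,s)\text{ contains no circuit of good sites for }\psi=f+\lambda^{-1/2}\phi_{\leq s}\big].
\]
The event only involves the values of $\psi$ on $\A^+(0,s)$.

\begin{definition}
A point $v\in\R^N$ is a \emph{seed} if there is $c>0$ such that for all large $\lambda$, $p(s_0,f)\leq e^{-c\lambda}$ whenever $\|f-v\|_\infty\leq c$.

A pair $(t,v)\in[0,\infty)\times\R^N$ is \emph{favourable} if there is $c>0$ such that for all large $\lambda$, $p(s,f)\leq e^{-c\lambda}$ whenever $\|f-v\|_\infty\leq c$, $s\geq s_0+2$ and $|\tau(s)-t|\leq c$.
\end{definition}

The favourable pairs form an open set, and a single $c$ works on any compact subset of it. By Lemma \ref{l.comp}, if $\{(t,v):t\in I\}$ is favourable for a compact set $I$, then
\begin{equation}\label{e.transfer}
\P\big[\A(z,s)\text{ contains no good circuit for }v+\lambda^{-1/2}\phi^D\big]\leq e^{-c\lambda}
\end{equation}
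for all large $\lambda$, all $s\geq s_0+2$ with $\tau(s)\in I$, and all $D,z$ as in that lemma.

\begin{theorem}\label{th.prop}
\begin{enumerate}[a)]
\item If $v$ is a seed, then $(0,v)$ is favourable.
\item If $(M_t)_{t\in[t_0,t_1]}$ is a smooth flow with $t_0\geq0$, and all points of $\{t_0\}\times M_{t_0}$ are favourable, then so are all points of $\{t_1\}\times M_{t_1}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th.mcf}]
Take $\lambda=g\log n$ and $s_0=0$, and call $y$ good if $\psi(y)\notin S$. Every point of $S^c$ is a seed, because $p(0,f)$ involves a bounded number of Gaussian variables of variance $c_*/\lambda$. Consider the union of $\{0\}\times S$ with the set of pairs which are not favourable. It is closed. By Theorem \ref{th.prop}, it equals $S$ at time $0$ and avoids smooth flows, so it is contained in the level set flow of $S$. Hence $(1,v)$ is favourable. Apply \eqref{e.transfer} with $D=\Lambda_{n-1}$, $z=0$ and $e^s=n/12$, for which $\tau(s)\to1$.
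\end{proof}

Theorem \ref{th.prop} rests on the next proposition. For a smooth flow, let $d(t,\cdot)$ be the signed distance to $M_t$. It is smooth near the flow and satisfies $\partial_td=\frac12\Delta d$ on $M_t$.

\begin{proposition}\label{pr.line}
Let $(M_t)_{t\in[t_0,t_1]}$ be a smooth flow. There exist $\eta_0,\eps_0,C_0>0$, and for each $\eps\in(0,\eps_0]$ some $c>0$, such that the following holds for large $\lambda$. Let $0\leq a\leq b-2$ with $\tau(b)-\tau(a)\leq\eps$, let $t'\in[t_0+\eps,t_1]$ and let $|d(t',v)|\leq\eta_0$. Set
\[
t_s=t'-\tau(b)+\tau(s),\qquad X_s=v+\lambda^{-1/2}\phi_{s,b},\qquad\cZ=\lceil e^a\rceil\Z^2\cap B(0,6e^b).
\]
With probability at least $1-e^{-c\lambda}$, there is a closed connected set $\Gamma\subset\A^-(0,b)$ separating $0$ from $\infty$ with the following property. For each $z\in\cZ$ within distance $e^a$ of $\Gamma$, there are numbers $(Y_j)_{j\in J}$ with $\sum_jY_j^2\leq C_0\eps$ such that for all $j\in J$,
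\begin{align}
\max_{y\in B(z,7e^j)}\|X_j(y)-X_j(z)\|&\leq Y_j,\label{e.line1}\\
|d(t_j,X_j(z))-d(t',v)|&\leq Y_j+C_0\eps\big(|d(t',v)|+\eps^{1/12}\big).\label{e.line2}
\end{align}
\end{proposition}

Since $b-a\leq2\pi\eps\lambda+C$, for large $\lambda$ we have
\begin{equation}\label{e.grid}
b-a\leq7\eps\lambda,\qquad\#\cZ\leq e^{13\eps\lambda}.
\end{equation}
The rest of the section is organised as follows.
\begin{itemize}
\item In Subsection \ref{ss.glue} we deduce Theorem \ref{th.prop} by gluing small circuits along $\Gamma$.
\item In Subsection \ref{ss.coupling} we construct the scalar field.
\item In Subsection \ref{ss.line} we obtain $\Gamma$ as a level line of that field.
\end{itemize}

\subsection{Gluing circuits.}\label{ss.glue}

\begin{proof}[Proof of Theorem \ref{th.prop}]
We start with a deterministic observation. Suppose that for each $z\in\cZ$ within distance $e^a$ of $\Gamma$, some annulus $\A(z,j)$ with $j\in J$ contains a good circuit. Then every $x\in\Gamma$ is surrounded by such a circuit, which lies within distance $7e^{b-2}<e^b$ of $x$. The union of these circuits is contained in $\A(0,b)$, and separates $0$ from $\infty$ because $\Gamma$ does. It therefore contains a good circuit of $\A(0,b)$.

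Next, for a background $f$ write
\[
f+\lambda^{-1/2}\phi_{\leq b}=f_j+\lambda^{-1/2}\phi_{\leq j},\qquad f_j=(f-v)+X_j .
\]
Fix $z$ and condition on $(f_j|_{\A^+(z,j)})_{j\in J}$. If $a\geq s_0$, then by \eqref{e.indep} the events ``$\A(z,j)$ contains no good circuit'' are conditionally independent, with probabilities $p(j,f_j(z+\cdot))$.

\smallskip\noindent\textbf{Step 1. Starting from a seed.}
Let $v$ be a seed with constant $c_1$. Take a flow of spheres of diameter at most $c_1/4$ which passes through $v$ at its final time $t'$. We apply Proposition \ref{pr.line} with $a=s_0$, any $b\geq s_0+2$ with $\tau(b)\leq\eps$, and any $f$ with $\|f-v\|_\infty\leq c_1/2$. If $\eps$ is small, \eqref{e.line1} and \eqref{e.line2} show that $\|f_a-v\|\leq c_1$ on $\A^+(z,a)$ for all $z\in\cZ$ within distance $e^a$ of $\Gamma$. For a given $z$, the probability that this bound holds and yet $\A(z,a)$ has no good circuit is at most $e^{-c_1\lambda}$. Hence
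\[
p(b,f)\leq e^{-c\lambda}+e^{13\eps\lambda}e^{-c_1\lambda}.
\]
Taking $\eps<c_1/14$ proves a).

\smallskip\noindent\textbf{Step 2. Advancing by a time $\eps$.}
Suppose that $t>0$, that $\eta\leq\eta_0$, and that the tube $T=\{|d(t,\cdot)|\leq\eta\}$ is favourable at time $t$, with a common constant $c_1$. Let $\eps\leq\eps_0$ and $t'=t+\eps\leq t_1$. We claim that $(t',v)$ is favourable whenever
\begin{equation}\label{e.step}
|d(t',v)|\leq\eta-C_0\eps(\eta+\eps^{1/12}).
\end{equation}
Let $c_2=\min(c_1,t)/2$, $|\tau(b)-t'|\leq c_2$ and $\|f-v\|_\infty\leq c_2$. Define $a$ by $\tau(a)=\tau(b)-\eps$. Then $a\geq s_0+2$ for large $\lambda$. Let $J'$ consist of the $2\ell$ smallest elements of $J$, where $\ell$ is a large constant. For $j\in J'$ we have $t_j=t+o(1)$ and $|\tau(j)-t|\leq c_1$.

Say that $j\in J'$ is \emph{safe} for $z$ if there is a point of $T$ within distance $c_1$ of all the values of $f_j$ on $\A^+(z,j)$. For a given $z$, the probability that $\ell$ scales are safe and have no good circuit is at most $4^\ell e^{-\ell c_1\lambda}$. By \eqref{e.grid}, if $\ell$ is large then with probability at least $1-e^{-\lambda}$ this happens for no $z\in\cZ$.

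Now work on the event of Proposition \ref{pr.line}, and let $z\in\cZ$ be within distance $e^a$ of $\Gamma$. By \eqref{e.line2} and \eqref{e.step}, $X_j(z)$ is within $Y_j+o(1)$ of $T$ for $j\in J'$. By \eqref{e.line1}, $j$ is then safe as soon as $Y_j\leq c_1/8$. This fails for at most $64C_0\eps/c_1^2$ scales, which is less than $\ell$ if $\ell$ is large. So $z$ has at least $\ell$ safe scales, and one of them carries a good circuit. Gluing proves the claim.

\smallskip\noindent\textbf{Step 3. Iteration.}
The favourable set is open. After increasing $t_0$ slightly, we may thus assume that $t_0>0$ and that a tube of width $\eta\in(0,\eta_0]$ around $M_{t_0}$ is favourable at time $t_0$. Apply Step 2 $m$ times with $\eps=(t_1-t_0)/m$. At time $t_1$ we obtain a favourable tube of width at least
\[
(1-C_0\eps)^m\eta-C_0(t_1-t_0)\eps^{1/12},
\]
which is positive for large $m$. This proves b).
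\end{proof}

\subsection{A scalar field for the normal component.}\label{ss.coupling}
From now on, filtrations and stochastic integrals run in the direction of decreasing $s$, from $b$ to $a$, and $d\phi_s$ is the increment of $s\mapsto\phi_{s,b}$. Let $V=B(0,20e^b)$.

If a unit vector field $\nu$ oscillates by $\omega$ over the range of $\sC_s$, then the covariance of $\nu\cdot d\phi_s$ differs from $\sC_s$ only at order $\omega^2$. The next lemma turns this into a coupling with error $o(\omega)$.

\begin{lemma}\label{l.coupling}
Let $\delta\in(0,1)$ and let $(\nu_s:V\to\R^N)_{s\in[a,b]}$ be bounded, continuous and adapted. There is an adapted scalar process $(W_{s,b})_{s\in[a,b]}$ on $V$, distributed as $(\phi^1_{s,b})_{s\in[a,b]}$, such that for each $z\in B(0,6e^b)$,
\[
E_s(z)=\int_s^b\nu_r(z)\cdot d\phi_r(z)-W_{s,b}(z)
\]
is a continuous martingale with the following property. If, at some $s$, we have $\|\nu_s(y)\|=1$ and $\|\nu_s(y)-\nu_s(y')\|\leq\omega e^{-s}|y-y'|$ for all $y,y'\in B(z,2e^s)$, then the quadratic variation of $E(z)$ grows at $s$ at rate at most
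\[
C\big(\delta^2\omega^2+\delta^{-10}\omega^4\big).
\]
\end{lemma}

\begin{proof}
Let $\varrho_s$ be a probability kernel on $B(0,\delta e^s)$ with $\|\nabla^i\varrho_s\|_{\ell^1}\leq C(\delta e^s)^{-i}$ for $i\leq5$. It is a point mass if $\delta e^s<1$. Extend $\nu_s$ by zero and put $\tilde\nu_s=\varrho_s*\nu_s$. Under the hypothesis, $\|\tilde\nu_s(z)-\nu_s(z)\|\leq\delta\omega$. So replacing $\nu$ by $\tilde\nu$ in $E(z)$ accounts for the term $C\delta^2\omega^2$.

We drop the index $s$. The matrix $\sK=(\sC|_{V\times V})^{1/2}$ is invertible by \eqref{e.fourier}, and on $V$ we may write $d\phi=\sK\,d\tilde\beta$ for a standard Brownian motion $\tilde\beta$ in $(\R^N)^V$. Define $U:(\R^N)^V\to\R^V$ by
\[
(\sK Uh)(y)=\tilde\nu(y)\cdot(\sK h)(y).
\]
Then $\tilde\nu\cdot d\phi=\sK U\,d\tilde\beta$, and
\[
UU^{T}=\sK^{-1}\Sigma\sK^{-1},\qquad\text{where }\ \Sigma(x,y)=\sC(x,y)\,\tilde\nu(x)\cdot\tilde\nu(y).
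\]
Choose measurably a polar decomposition $U=(UU^T)^{1/2}O$ with $OO^T=I$. By L\'evy's characterisation, $d\beta'=O\,d\tilde\beta$ defines a standard Brownian motion in $\R^V$. We set $dW=\sK\,d\beta'$, which has the required law. Moreover
\[
\tilde\nu\cdot d\phi-dW=\sK\big((UU^T)^{1/2}-I\big)\,d\beta'.
\]
Since $|\sqrt x-1|\leq|x-1|$ for $x\geq0$, the quadratic variation of this difference at the site $z$ grows at rate
\begin{equation}\label{e.rate}
\big\|((UU^T)^{1/2}-I)\sK\mathbf 1_z\big\|^2\leq\big\|(UU^T-I)\sK\mathbf 1_z\big\|^2=\|\sK^{-1}F\|^2,
\end{equation}
where $F(y)=\sC(z,y)\big(\tilde\nu(z)\cdot\tilde\nu(y)-1\big)$.

For unit vectors, $\nu\cdot\nu'-1=-\frac12\|\nu-\nu'\|^2$. Hence $F=\sC(z,\cdot)\,(\varrho*q)$ on $\Z^2$, where
\[
q(y)=-\tfrac12\mathbf 1_{y\in B(z,2e^s)}\sum_{z'}\varrho(z-z')\|\nu(z')-\nu(y)\|^2,\qquad|q|\leq C\omega^2 .
\]
It follows that $|\nabla^i(\varrho*q)|\leq C\omega^2(\delta e^s)^{-i}$. The discrete Leibniz rule and \eqref{e.deriv} then give $\|\nabla^iF\|_{\ell^2}\leq C\delta^{-5}\omega^2e^{(1-i)s}$ for $i\leq5$.

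Finally, $\|\sK^{-1}F\|^2$ is the supremum of $2\langle F,h\rangle-\langle h,\sC h\rangle$ over functions $h$ supported in $V$. Removing the constraint on the support and using the lower bound in \eqref{e.fourier}, we find
\[
\|\sK^{-1}F\|^2\leq C\int\frac{|\hat F(p)|^2}{\hat\sC(p)}\,dp\leq Ce^{-2s}\big(\|F\|_{\ell^2}^2+e^{10s}\|\nabla^5F\|_{\ell^2}^2\big)\leq C\delta^{-10}\omega^4 .
\]
Together with \eqref{e.rate}, this proves the lemma.
\end{proof}

\subsection{The vector field along a scalar level line.}\label{ss.line}

\begin{proof}[Proof of Proposition \ref{pr.line}]
In this proof the constants $C$ depend on the flow but not on $\eps$. Choose $\eta_0$ so that $d$ is smooth on $\{|d|<5\eta_0\}$. Let $u=\zeta(d)$, where $\zeta$ is smooth, odd and non-decreasing, with $\zeta(r)=r$ on $[0,3\eta_0]$ and $\zeta$ constant on $[4\eta_0,\infty)$. The derivatives of $u$ are bounded, its spatial gradient $Du$ has norm $1$ where $|u|<3\eta_0$, and $\partial_tu-\frac12\Delta u$ vanishes on $M_t$. Consequently
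\begin{equation}\label{e.pde}
|\partial_tu-\tfrac12\Delta u|\leq C|u|\quad\text{everywhere}.
\end{equation}
Apply Lemma \ref{l.coupling} with $\nu_s(y)=Du(t_s,X_s(y))$ and $\delta=\eps^{1/12}$. Let $W_{\leq a}$ be an independent scalar field, and put $W_{\leq s}=W_{\leq a}+W_{a,b}-W_{s,b}$. We extend scalar fields to the plane by linear interpolation on the two triangles of each lattice square.

Write $u_s=u(t_s,X_s(z))$, so that $u_b=d(t',v)$. It\^o's formula and \eqref{e.pde} give
\begin{equation}\label{e.ito}
|u_s-u_b|\leq\frac{|W_{s,b}(z)|+|E_s(z)|}{\sqrt\lambda}+C\eps\sup_{r\in[s,b]}|u_r| .
\end{equation}

\smallskip\noindent\textbf{Step 1. Estimates at all grid points.}
Let $Z'_j(z)$ be the analogue of $Z_j(z)$ for $W$. Let $K_j(z)$ be the smallest $K\geq0$ for which $\A^-(z,j)$ contains the two circuits of Lemma \ref{l.scalar} for $W_{\leq j}$. For fixed $z$, the variables $K_j(z)$ are independent by \eqref{e.indep}, and $\E e^{cK_j^2}\leq C$. We combine the exponential Markov inequality, Lemma \ref{l.osc} with $x=14\eps\lambda$, and \eqref{e.grid}. With probability at least $1-Ce^{-\eps\lambda}$,
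\begin{equation}\label{e.sum}
\sum_{j\in J}\big(Z_j(z)^2+Z'_j(z)^2+K_j(z)^2\big)\leq C\eps\lambda\qquad\text{for all }z\in\cZ .
\end{equation}

Let $s^*=s^*(z)$ be the largest $s\in[a,b]$ with $|u_s|\geq2\eta_0$, or $s^*=a$ if there is none. This is a stopping time. Suppose that \eqref{e.sum} holds and that $s\in I_j$, $s\geq s^*$. On $B(z,2e^s)$ we then have $\|X_s-X_s(z)\|\leq C\sqrt\eps<\eta_0$, provided $\eps_0$ is small. So the hypothesis of Lemma \ref{l.coupling} holds with $\omega=CZ_j(z)/\sqrt\lambda\leq C\sqrt\eps$. Summing over $j$, the quadratic variation of $E(z)$ up to $s^*$ is at most
\[
C(\delta^2+\delta^{-10}\eps)\sum_{j\in J}\frac{Z_j(z)^2}{\lambda}\leq C\eps^{7/6}.
\]
A continuous martingale started at $0$ leaves $[-x,x]$ before its quadratic variation exceeds $\varsigma$ with probability at most $2e^{-x^2/2\varsigma}$. By \eqref{e.grid}, outside a further event of probability $2e^{-\eps\lambda}$,
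\begin{equation}\label{e.err}
\sup_{s\geq s^*(z)}|E_s(z)|\leq C\eps^{13/12}\sqrt\lambda\qquad\text{for all }z\in\cZ .
\end{equation}

\smallskip\noindent\textbf{Step 2. The level line.}
Let $K=\eps^2\sqrt\lambda$. By Lemma \ref{l.scalar}, with probability at least $1-Ce^{-c\eps^4\lambda}$ the annulus $\A^-(0,b)$ contains a circuit on which $W_{\leq b}\geq-K$ and one on which $W_{\leq b}\leq K$. A curve crossing the annulus meets both circuits, and so by continuity it meets $\{|W_{\leq b}|\leq K\}$. Thus the polygonal set $\A^-(0,b)\cap\{|W_{\leq b}|\leq K\}$ separates $0$ from $\infty$. By Janiszewski's theorem, so does one of its finitely many components. We call it $\Gamma$. Its diameter is at least $8e^b$.

Let $z\in\cZ$ be within distance $e^a$ of $\Gamma$, and let $j\in J$. Since $\Gamma$ is connected, it meets both circuits in the definition of $K_j(z)$. At an intersection point with the first one, $W_{j,b}=W_{\leq b}-W_{\leq j}\leq K+K_j(z)$. At an intersection point with the second one, $W_{j,b}\geq-K-K_j(z)$. Therefore
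\begin{equation}\label{e.W}
|W_{s,b}(z)|\leq\eps^2\sqrt\lambda+K_j(z)+CZ'_j(z)\qquad\text{for }s=j\text{, and hence for all }s\in I_j .
\end{equation}

\smallskip\noindent\textbf{Step 3. Conclusion.}
Fix $z$ as in Step 2. By \eqref{e.sum} and \eqref{e.W}, $|W_{s,b}(z)|\leq C\sqrt{\eps\lambda}$ for all $s\in[a,b]$. Inserting this and \eqref{e.err} in \eqref{e.ito} gives $|u_s-u_b|\leq C\sqrt\eps<\eta_0$ for $s\geq s^*$. So $|u_s|$ never reaches $2\eta_0$. This means that $s^*=a$, that $u_s=d(t_s,X_s(z))$ for all $s$, and that $\sup_s|u_s|\leq|u_b|+C\sqrt\eps$.

We now use \eqref{e.ito} once more, at $s=j$, together with \eqref{e.err} and \eqref{e.W}. This gives \eqref{e.line2} with
\[
Y_j=C\lambda^{-1/2}\big(Z_j(z)+Z'_j(z)+K_j(z)\big).
\]
The bound \eqref{e.line1} follows from the definition of $Z_j$, and the bound on $\sum_jY_j^2$ is \eqref{e.sum}.
\end{proof}

\section{The depth of the exit sets}\label{s.depth}

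We now prove Theorem \ref{th.main}. Take $\lambda=g\log\xi$, so that by \eqref{e.xi},
\[
R+2\sqrt g\log k=\sqrt{(N-1)\lambda},\qquad\tau(t\log\xi)=t+O(1/\lambda).
\]
The estimates we need all say that some probability is at most $\xi^{-c}$ once $\xi\geq\xi_0$. If such an estimate failed, there would be a sequence of parameters with $\xi\to\infty$ along which that probability is $\xi^{-o(1)}$. It is therefore enough to prove them, with $c$ depending on the sequence, along sequences for which
\[
\frac R{\sqrt\lambda}\to\rho,\qquad\frac{\log k}{\sqrt\lambda}\to\kappa,\qquad\rho+2\sqrt g\,\kappa=\sqrt{N-1}.
\]
For a rescaled field $\psi$, a site is low if $\|\psi(y)\|\leq R/\sqrt\lambda$. We use two rules.
\begin{itemize}
\item \emph{The blocking rule.} A site $y$ is good if $B(y,k)$ contains no low site. We take $e^{s_0}=k\lambda$.
\item \emph{The connecting rule.} If $\kappa=0$, a site is good if it is low, and $s_0=0$. If $\kappa>0$, a site $y$ is good if $B(y,k/5)$ contains a low site, and $e^{s_0}=k$.
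\end{itemize}

\begin{lemma}\label{l.block}
For the blocking rule, every $v$ with $\|v\|>\sqrt{N-1}$ is a seed.
\end{lemma}

\begin{lemma}\label{l.connect}
Let $\kappa>0$ and $\|v\|<\sqrt{N-1}$. There is $c>0$ such that for large $\lambda$, if $k/100\leq e^s\leq k$ and $\|f-v\|_\infty\leq c$, then $f+\lambda^{-1/2}\phi_{\leq s}$ has a low site in $B(0,k/100)$ with probability at least $1-e^{-c\lambda}$.
\end{lemma}

We first deduce the theorem, and prove the lemmas in Subsection \ref{ss.seeds}.

\subsection{Shrinking spheres.}

\begin{proposition}\label{pr.spheres}
The pair $(t,0)$ is favourable for the blocking rule if $t>1$, and for the connecting rule if $0\leq t<1$.
\end{proposition}

\begin{proof}
For the connecting rule, every $v$ with $\|v\|<\sqrt{N-1}$ is a seed. If $\kappa=0$, this follows from $R/\sqrt\lambda\to\sqrt{N-1}$ and a Gaussian tail bound at boundedly many sites. If $\kappa>0$, apply Lemma \ref{l.connect} to a bounded number of boxes to make all sites of $\A(0,s_0)$ good.

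For $w\neq0$, the spheres with centre $w$ and radius $\sqrt{\|w\|^2+(N-1)(t-r)}$, $r\in[0,t]$, form a smooth flow which passes through $0$ at time $t$. If $w$ is small, the initial sphere lies in $\{\|v\|>\sqrt{N-1}\}$ when $t>1$, and in $\{\|v\|<\sqrt{N-1}\}$ when $t<1$. In both cases it consists of seeds for the relevant rule, and Theorem \ref{th.prop} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.main} i)]
We use the blocking rule. Let $m=\lceil\xi^{1+\delta/2}\rceil$ and $D_z=B(z,10m)$ for $z\in m\Z^2$. Call $z$ \emph{open} for a field if $\A(z,\log m)$ has no good circuit. By Proposition \ref{pr.spheres} and \eqref{e.transfer}, $z$ is open for $\lambda^{-1/2}\phi^{D_z}$ with probability at most $\xi^{-c}$. This is a decreasing event of the norm of the field.

By Le Jan's isomorphism \cite{LJ}, $\frac12\|\phi^D\|^2$ is the occupation field of the loop soup of intensity $N/2$ in $D$. The loops contained in disjoint subsets of $\Lambda_{n-1}$ form independent soups, and their occupation fields are smaller than the total one. So $i$ given points, whose boxes $D_z$ are disjoint and contained in $\Lambda_{n-1}$, are all open for $\lambda^{-1/2}\phi$ with probability at most $\xi^{-ci}$.

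The bound in i) is trivial unless $r\geq\xi^{1+\delta}$, which we now assume. Suppose that $\dep(A_{R,k})\geq r$. Filling in the jumps of a $k$-path of low sites, we get a nearest-neighbour path of bad sites from $\partial\Lambda_n$ to depth $r$. Every $z\in m\Z^2$ within distance $m$ of this path, with $D_z\subset\Lambda_{n-1}$, is open. Hence there is a self-avoiding path of $\ell=\lfloor r/m\rfloor-20$ such points in $m\Z^2$, diagonal steps being allowed. At least $c\ell$ of them have disjoint boxes. Therefore, for large $\xi$,
\[
\P[\dep(A_{R,k})\geq r]\leq Cn^2\,8^\ell\,\xi^{-c\ell}\leq n^2e^{-\ell}\leq n^2e^{-r/\xi^{1+\delta}}.\qedhere
\]
\end{proof}

\begin{remark}
The same argument applies to the GFF on $\Z^2$ rooted at the origin, once the boxes containing the origin are discarded. For $\xi\geq\xi_0$ and $|x-y|\geq\xi^{1+\delta}$, a $k$-path of low sites joins $x$ to $y$ with probability at most $\exp(-|x-y|/\xi^{1+\delta})$. This makes the first decay rate in \cite[Theorem 1.2]{AGS} quantitative.
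\end{remark}

\begin{proof}[Proof of Theorem \ref{th.main} ii)]
We use the connecting rule. If $\kappa=0$ we replace $k$ by $1$, which only shrinks the exit set, and keep the same $\lambda$ and $\xi$. Let $r=\min(\xi^{1-\delta},(1-\delta)n)$. We may assume $r>k$, since the exit set contains all sites of depth at most $k$. A nearest-neighbour path of good sites which starts at depth $\lfloor k/2\rfloor$ is contained in $A_{R,k}$, because the low sites attached to it form a $k$-path from the boundary. We construct such a path reaching depth $r$.

Fix a large integer $L=L(\delta)$ and let $d_0=Lk$. With probability at least $1-e^{-c\lambda}$, all the sites $(n-i,0)$ with $\lfloor k/2\rfloor\leq i\leq\min(d_0,n)$ are good. If $\kappa=0$, this is because there are boundedly many of them and they have bounded variance. If $\kappa>0$, apply Lemmas \ref{l.comp} and \ref{l.connect}, with $v=0$ and $e^s=k/100$, at boundedly many points of this segment. If $d_0\geq r$ we are done.

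Otherwise let $\eta=\delta/10$ and $d_{i+1}=\lfloor(1+3\eta/2)d_i\rfloor$, and stop at the first $i$ with $d_i\geq(1+\delta/2)r$. All the $d_i$ are at most $n$. Consider the annuli $\A(z_i,s^{(i)})$ with centre $z_i=(n-d_i,0)$ and inner radius $3e^{s^{(i)}}=\eta d_i$. There are $O(\lambda)$ of them. For large $L$ they satisfy $s^{(i)}\geq s_0+2$, and also $\tau(s^{(i)})\leq1-\delta/2$ for large $\lambda$. By Proposition \ref{pr.spheres} and \eqref{e.transfer}, they all contain good circuits with probability at least $1-e^{-c\lambda}$.

The inner squares of two consecutive annuli overlap, and neither is contained in the outer square of the other. Consecutive circuits thus intersect. The first circuit meets the initial segment, and the last one lies at depth at least $(1-2\eta)(1+\delta/2)r\geq r$.
\end{proof}

\subsection{The contribution of the jumps.}\label{ss.seeds}
It remains to prove the two lemmas. Together they say that allowing jumps of size $k$ amounts to increasing $R$ by $2\sqrt g\log k$, the maximum of a scalar GFF in a box of size $k$.

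\begin{proof}[Proof of Lemma \ref{l.block}]
Let $e=v/\|v\|$. Choose $c>0$ such that $h:=\|v\|-\rho-2c>2\sqrt g\,\kappa$. If $\|f-v\|_\infty\leq c$ and $\lambda$ is large, every low site $y$ satisfies $e\cdot\phi_{\leq s_0}(y)\leq-h\sqrt\lambda$.

Let $m=\lfloor\eta\sqrt\lambda\rfloor$ with $\eta>0$ small. If $\A(0,s_0)$ has no good circuit, then by planar duality it is crossed by a path of bad sites, with diagonal steps allowed. So there are low sites $y_1,\dots,y_m$ with $\big||y_i|-(4+i/m)e^{s_0}\big|\leq k+1$. In particular $|y_i-y_{i'}|\geq|i-i'|e^{s_0}/(2m)$.

Recall that $s_0=(\kappa+o(1))\sqrt\lambda$. The number of such sequences of sites is at most $\exp(m\sqrt\lambda(2\kappa+o(1)))$. For each of them, $\sum_ie\cdot\phi_{\leq s_0}(y_i)$ has variance at most
\[
m\sigma(s_0)+C\sum_{i\neq i'}\log\frac{2m}{|i-i'|}\leq m\sqrt\lambda\,(g\kappa+C\eta+o(1)).
\]
A union bound yields
\[
p(s_0,f)\leq\exp\Big(m\sqrt\lambda\Big(2\kappa-\frac{h^2}{2(g\kappa+C\eta)}+o(1)\Big)\Big).
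\]
Since $h^2>4g\kappa^2$, the exponent is at most $-c'\lambda$ for some $c'>0$ if $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.connect}]
Put $\ell=\log k=(\kappa+o(1))\sqrt\lambda$. After a rotation, $v=-\|v\|e_1$. Let $h=(\|v\|-\rho)_+/\kappa$, so that $h<2\sqrt g$. Fix a small $\eta>0$ and suppose that $\|f-v\|_\infty\leq\kappa\eta^2$. Since $R\geq1$, a site $y$ is low as soon as $\phi_{\leq s}(y)$ belongs to a certain deterministic unit ball, whose centre is within $2\eta^2\ell$ of $h\ell e_1$.

Let $s_1=\eta\ell$ and $s_2=(1-\eta)\ell$. In $B(0,k/100)$, place $m\asymp k^{2\eta}$ boxes $Q_i$ of radius $e^{s_2}$, centred on a grid of mesh $\lceil4e^{s_2}\rceil$. The fields $\phi_{\leq s_2}|_{Q_i}$ are independent. We treat three ranges of scales in turn.

\smallskip\noindent\textbf{Step 1. Coarse scales.}
By \eqref{e.sob}, the variable $m^{-1}\sum_i\max_{Q_i}\|\phi_{s_2,s}\|$ has mean $O(\sqrt\ell)$. It is a supremum of centred Gaussian variables, indexed by a site $y_i\in Q_i$ and a unit vector for each $i$. Their variances are at most
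\[
\frac C{m^2}\Big(m\ell+\sum_{i\neq i'}\log_+\frac{k}{|y_i-y_{i'}|}\Big)\leq C .
\]
By the Borell--TIS inequality, with probability at least $1-e^{-c\ell^2}$, at least half of the boxes satisfy $\max_{Q_i}\|\phi_{s_2,s}\|\leq\eta^2\ell$. We condition on $\phi_{s_2,s}$ and consider one of these boxes.

\smallskip\noindent\textbf{Step 2. Intermediate scales.}
The maximum of the scalar GFF in a box of size $r$, taken over a concentric box of comparable size, is $(2\sqrt g+o(1))\log r$ in probability \cite[Theorem 2]{BDG}. By Lemma \ref{l.comp}, with probability tending to one,
\[
\max_{Q_i}\phi^1_{\leq s_2}\geq2\sqrt g\,(1-2\eta)\ell ,
\]
and the symmetric bound holds for the minimum. Union bounds show that, also with probability tending to one, $\max_{Q_i}|\phi^1_{\leq s_1}|\leq C\sqrt\eta\,\ell$ and $\max_{Q_i}|\nabla\phi^1_{s_1,s_2}|\leq1$. If $\eta$ is small, $\phi^1_{s_1,s_2}$ then takes on $Q_i$ both negative values and values above $h\ell$. So with probability at least $1/2$ there is $y\in Q_i$ with $|\phi^1_{s_1,s_2}(y)-h\ell|\leq1$. We choose $y$ as a function of $\phi^1_{s_1,s_2}|_{Q_i}$ and condition on this field as well.

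\smallskip\noindent\textbf{Step 3. Fine scales and the other coordinates.}
The vector
\[
\big(\phi^1_{\leq s_1}(y),\phi^2_{\leq s_2}(y),\dots,\phi^N_{\leq s_2}(y)\big)
\]
has independent centred Gaussian coordinates, with variances between $g\eta\ell/2$ and $\ell$. The site $y$ is low if this vector falls in a given unit ball within distance $4\eta^2\ell$ of the origin. This has probability at least $c\,\ell^{-N/2}e^{-C\eta^3\ell}$, which exceeds $k^{-\eta}$ for small $\eta$ and large $\lambda$.

By independence of the boxes, the probability that none of them contains a low site is at most
\[
e^{-c\ell^2}+(1-k^{-\eta}/2)^{m/2}\leq e^{-c'\lambda}.\qedhere
\]
\end{proof}

\begin{thebibliography}{GNQ24}

\bibitem[AGS25]{AGS} J.~Aru, C.~Garban and A.~Sep\'ulveda. Percolation for 2D classical Heisenberg model and exit sets of vector valued GFF. \emph{Comm. Math. Phys.} 406:37, 2025. Numbering as in arXiv:2212.06767v1.

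\bibitem[BS07]{BaS} I.~Bakas and C.~Sourdis. Dirichlet sigma models and mean curvature flow. \emph{J. High Energy Phys.} 06:057, 2007.

\bibitem[BS98]{BS} G.~Barles and P.~E.~Souganidis. A new approach to front propagation problems: theory and applications. \emph{Arch. Ration. Mech. Anal.} 141, 1998.

\bibitem[Bau13]{Bau} R.~Bauerschmidt. A simple method for finite range decomposition of quadratic forms and Gaussian fields. \emph{Probab. Theory Related Fields} 157, 2013.

\bibitem[BDG01]{BDG} E.~Bolthausen, J.-D.~Deuschel and G.~Giacomin. Entropic repulsion and the maximum of the two-dimensional harmonic crystal. \emph{Ann. Probab.} 29, 2001.

\bibitem[DHY26]{DHY} J.~Ding, F.~Huang and P.~Yang. Exponential decay for the two-dimensional Heisenberg model. arXiv:2611.04908, 2026.

\bibitem[EMZ20]{EMZ} R.~Eldan, D.~Mikulincer and A.~Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.} 48, 2020.

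\bibitem[EFP17]{EFP} A.~Etheridge, N.~Freeman and S.~Penington. Branching Brownian motion, mean curvature flow and the motion of hybrid zones. \emph{Electron. J. Probab.} 22, 2017.

\bibitem[FX26]{FX} X.~Fang and Y.~Xu. Tightness of bulk crossing heights for the planar discrete Gaussian free field. arXiv:2611.20051, 2026.

\bibitem[GNQ24]{GNQ} Y.~Gao, P.~Nolin and W.~Qian. Percolation of discrete GFF in dimension two II. Connectivity properties of two-sided level sets. arXiv:2409.16273, 2024.

\bibitem[HW18]{HW} O.~Hershkovits and B.~White. Avoidance for set-theoretic solutions of mean-curvature-type flows. arXiv:1809.03026, 2018.

\bibitem[Ilm94]{Ilm} T.~Ilmanen. Elliptic regularization and partial regularity for motion by mean curvature. \emph{Mem. Amer. Math. Soc.} 108(520), 1994.

\bibitem[LJ11]{LJ} Y.~Le Jan. \emph{Markov paths, loops and fields}. Lecture Notes in Math. 2026, Springer, 2011.

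\bibitem[Lup16]{Lupu} T.~Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44, 2016.

\bibitem[Ope26]{OAI} OpenAI. Exponential decay in two-dimensional classical $O(n)$ models. Preprint, github.com/openai/math, 2026.

\bibitem[Zha18]{Zhai} A.~Zhai. Exponential concentration of cover times. \emph{Electron. J. Probab.} 23, 2018. arXiv:1407.7617.

\end{thebibliography}

\end{document}
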